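\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{result}[definition]{Result}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{example}[definition]{Example}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\smoo}{\mathcal{C}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\Levi}{\mathcal{L}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
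\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The Kobayashi metric and optimal exponents]{The Kobayashi metric determines the optimal exponents in the complex Monge--Amp\`ere and $\dbar$-Neumann problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a pseudoconvex domain with Lipschitz boundary, we bound the sublevel sets of the pluricomplex Green function, up to logarithmic factors, by the size of the analytic discs that lie near the boundary. We deduce that: $(i)$~on a pseudoconvex domain with $\smoo^2$ boundary, the optimal H\"older exponent in the Dirichlet problem for the complex Monge--Amp\`ere equation is twice the growth exponent of the Kobayashi metric; $(ii)$~on a smooth pseudoconvex domain, the optimal order of subellipticity for $(0,1)$-forms equals that growth exponent, so that Catlin's necessary condition is sufficient up to the endpoint; $(iii)$~at a boundary point of D'Angelo type $m$ in $\C^n$, subelliptic estimates hold of every order less than $2^{n-2}/m^{n-1}$. The last bound is optimal.
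\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{S:intro}

Lower bounds for the Kobayashi metric are usually deduced from the existence of plurisubharmonic functions with large complex Hessian. We show that on pseudoconvex domains this deduction can be reversed with an arbitrarily small loss in the exponent. This answers the following two questions.
\begin{itemize}
\item[(1)] On which weakly pseudoconvex domains are the solutions of the complex Monge--Amp\`ere equation with regular data H\"older continuous, and with what exponent?
\item[(2)] What is the optimal order of a subelliptic estimate in the $\dbar$-Neumann problem for $(0,1)$-forms, and how small can it be at a point of given type?
\end{itemize}
By an optimal exponent we always mean a supremum. We do not decide when the supremum is attained.

Throughout, $\Omega$ is a bounded pseudoconvex domain in $\C^n$, $n\geq2$. We write $\delta_\Omega$ for the distance to $\partial\Omega$, and $k_\Omega$ and $b_\Omega$ for the Kobayashi and Bergman metrics. The Dirichlet problem in (1) is
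\begin{equation}\label{E:MA}
u\in\smoo(\overline\Omega)\cap{\sf psh}(\Omega),\qquad (dd^cu)^n=f\,dV,\qquad u|_{\partial\Omega}=\varphi,
\end{equation}
where $dV$ is Lebesgue measure. As in Bharali--Masanta \cite{BM}, the solution with $f=0$ and $\varphi=-2\|\cdot\|^2$ is called the \emph{canonical function} of $\Omega$, if it exists.

\subsection{H\"older regularity for the complex Monge--Amp\`ere equation}
A modulus of continuity for the canonical function gives a lower bound for $k_\Omega$; see \cite[Proposition~3.4]{BM}, and also \cite{BB}. Bharali and Masanta used this to exhibit domains on which \eqref{E:MA} is solvable but H\"older regularity fails. They also noted how little is known about this question on weakly pseudoconvex domains with $\smoo^2$ boundary. Our first theorem says that slow growth of $k_\Omega$ is the only obstruction.

\begin{theorem}\label{T:MA}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain with Lipschitz boundary. There is an $\eps_0\in(0,1/2]$, which equals $1/2$ if $\partial\Omega$ is of class $\smoo^2$, such that the following are equivalent for each $\eps\in(0,\eps_0]$.
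\begin{itemize}
\item[$(a)$] For each $s\in(0,\eps)$ there is a $c>0$ such that $k_\Omega(z;v)\geq c\,\delta_\Omega(z)^{-s}\|v\|$ on $\Omega\times\C^n$.
\item[$(b)$] For each $s\in(0,\eps)$ there is a $c>0$ such that $b_\Omega(z;v)\geq c\,\delta_\Omega(z)^{-s}\|v\|$ on $\Omega\times\C^n$.
\item[$(c)$] For each $s\in(0,\eps)$, each $\varphi\in\smoo^{1,1}(\C^n)$, and each $f\geq0$ with $f^{1/n}\in\smoo^{0,2s}(\overline\Omega)$, the problem \eqref{E:MA} has a solution in $\smoo^{0,2s}(\overline\Omega)$.
\item[$(d)$] The canonical function exists and lies in $\smoo^{0,2s}(\overline\Omega)$ for each $s\in(0,\eps)$.
\end{itemize}
\end{theorem}

The earlier sufficient conditions for H\"older regularity, from Bedford--Taylor \cite{BT} to \cite{Li,HK,BKP}, start from plurisubharmonic barriers or weights. Here these are constructed from a condition on analytic discs alone. That H\"older regularity forces a smooth boundary to be of finite type is due to Coman \cite{Co}.

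\begin{remark}
Some rate of growth in $(a)$ is needed even for the canonical function to exist. Sibony \cite{Sib} constructed smooth pseudoconvex domains that have no analytic discs in the boundary but are not $B$-regular.
\end{remark}

\subsection{The optimal order of subellipticity}
Suppose that $\partial\Omega$ is $\smoo^\infty$-smooth, with defining function $r$, and let $p\in\partial\Omega$. A \emph{subelliptic estimate of order $s>0$} holds at $p$ if
\[
\|\alpha\|_{s}^2\leq C\big(\|\dbar\alpha\|^2+\|\dbar^*\alpha\|^2+\|\alpha\|^2\big)
\]
for all smooth $(0,1)$-forms $\alpha$ on $\overline\Omega$ that lie in the domain of $\dbar^*$ and are supported in some fixed neighbourhood of $p$. Here $\|\cdot\|_s$ is the $L^2$-Sobolev norm. Let $\eps(p)$ be the supremum of such $s$, with $\eps(p)=0$ if there is none. Let $\kappa(p)$ be the supremum of all $s\geq0$ such that $k_\Omega(z;v)\geq c\,\delta_\Omega(z)^{-s}\|v\|$ for some $c>0$, all $v$, and all $z\in\Omega$ near $p$.

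The D'Angelo type $\Delta(p)$ is the supremum of $\ord(r\circ\gamma)/\ord(\gamma-p)$ over all non-constant holomorphic germs $\gamma:(\C,0)\to(\C^n,p)$. Following Kohn's work \cite{Ko}, Catlin \cite{C1,C2} proved that $\eps(p)>0$ if and only if $\Delta(p)<\infty$. The equality $\eps(p)=1/\Delta(p)$ holds in $\C^2$ and for convex domains (see \cite{FS}), but fails in general when $n\geq3$. The reason is that curves not passing through $p$ also matter. The following notion is taken from \cite{C1}.

\begin{definition}\label{D:T}
We denote by $T(p)$ the supremum of all $T>0$ for which there exist positive numbers $t_j\to0$ and holomorphic maps $\phi_j:\D\to\C^n$ with $\phi_j(0)\to p$ and
\begin{equation}\label{E:family}
\|\phi_j'(0)\|=t_j,\qquad \sup_\D\|\phi_j'\|\leq2t_j,\qquad \sup_\D|r\circ\phi_j|\leq t_j^{T}.
\end{equation}
\end{definition}

Catlin \cite{C1} showed that $\eps(p)\leq1/T(p)$. We prove that equality always holds.

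\begin{theorem}\label{T:sub}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain with $\smoo^\infty$ boundary. Then
\[
\eps(p)=\kappa(p)=1/T(p)\qquad\text{for every }p\in\partial\Omega .
\]
\end{theorem}

The lower bound for $\eps(p)$ in \cite{C2} decays at least exponentially with the type. The effective versions of Kohn's algorithm in \cite{Siu,KZ} and the sharp estimates in \cite{CD,DM} concern special classes of domains. D'Angelo conjectured (see \cite{DA2}) that the order of subellipticity is at least the reciprocal of a certain multiplicity, which in turn is at most $2(\Delta(p)/2)^{n-1}$. Theorem~\ref{T:sub} reduces this to a question about discs, to which his methods apply.

\begin{theorem}\label{T:type}
Let $\Omega$ be as in Theorem~\ref{T:sub}, and let $p\in\partial\Omega$ have finite type $m=\Delta(p)$. Then
\[
m\leq T(p)\leq2(m/2)^{n-1}.
\]
In particular, subelliptic estimates of every order $s<2^{n-2}/m^{n-1}$ hold at $p$.
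\end{theorem}

The upper bound is attained for every $n$ and every even $m$; see Example~\ref{Ex:sharp}. Our proofs use neither multiplier ideals nor the multitype, so they also give a short proof that finite type implies subellipticity. For the Monge--Amp\`ere equation we obtain the following.

\begin{corollary}\label{C:MA}
Let $\Omega$ be as in Theorem~\ref{T:sub}, and put $T=\sup_pT(p)$ and $m=\sup_p\Delta(p)$. Then $\Omega$ has a H\"older continuous canonical function if and only if $m<\infty$. In that case the optimal H\"older exponent is $2/T$, and $(2/m)^{n-1}\leq2/T\leq2/m$.
\end{corollary}

\subsection{Analytic discs and the Green function}
These results rest on one estimate. Let $G_w$ be the pluricomplex Green function of $\Omega$ with pole $w$, and put
\[
R_\Omega(t):=\sup\{\|\phi'(0)\|:\ \phi:\D\to\Omega\text{ is holomorphic and }\delta_\Omega\circ\phi\leq t\}.
\]

\begin{theorem}\label{T:green}
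Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain with Lipschitz boundary. There are constants $C,N$ with the following property. If $\delta:=\delta_\Omega(w)$ is sufficiently small and $L:=\log(1/\delta)$, then
\[
\diam\{G_w<-3\}\leq CL^{3n+1}R_\Omega(\delta L^N)
\quad\text{and}\quad
b_\Omega(w;v)\geq\frac{\|v\|}{CL^{3n+1}R_\Omega(\delta L^N)}
\]
for all $v\in\C^n$.
\end{theorem}

In \cite{Cho,Mc}, lower bounds for $k_\Omega$ and $b_\Omega$ near a point of finite type are derived from Catlin's work. Our argument runs in the opposite direction. We enclose $\{G_w<-3\}$ in an open set that is a branched covering of the ball with only $O(L^n)$ sheets. Such a covering has few branch points over a suitable complex line. So its local inverses are analytic discs defined on fairly large discs, and they cannot all be short unless $\{G_w<-3\}$ is small.

Approximation by such coverings, or special analytic polyhedra, goes back to Bishop \cite{Bi}, and was used in pluripotential theory by Nivoche \cite{Ni} and Poletsky \cite{Po}. What is new here is the logarithmic bound on the degree. We get it by applying a random linear projection to Demailly's approximation \cite{De2} of the Green function.

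\section{Two examples}\label{S:ex}

\subsection{Notation}
We write $\D$ for the unit disc, $\B^n$ for the unit ball, and $\B^n(z,t)$ for the ball with centre $z$ and radius $t$. The Levi form of a function $\lambda$ is $\Levi\lambda(v)=\sum\lambda_{j\bar k}v_j\overline{v}_k$. Thus $b_\Omega^2=\Levi\log K$, where $K$ is the Bergman kernel on the diagonal. A Lipschitz boundary is one that is locally a Lipschitz graph. The letters $c,C$ denote positive constants that may change from line to line. Whenever a pole $w$ has been chosen,
\[
\delta:=\delta_\Omega(w),\qquad L:=\log(1/\delta),
\]
and the constants do not depend on $w$. We shall use the Schwarz lemma in the form
\begin{equation}\label{E:schwarz}
G_w(\phi(\zeta))\leq\log|\zeta|\quad\text{for every holomorphic }\phi:\D\to\Omega\text{ with }\phi(0)=w.
\end{equation}

\subsection{Examples}
The first example is of the kind that D'Angelo used to show that $\Delta$ is not upper semicontinuous; see \cite{DA1}.

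\begin{example}\label{Ex:sharp}
For each integer $\ell\geq1$, a boundary point with $\Delta(p)=2\ell$ and $T(p)=2\ell^{\,n-1}$.
\end{example}

Let $\Omega$ be a smoothly bounded pseudoconvex domain defined near $p=0$ by
\[
r=\re z_n+\sum_{j=1}^{n-2}|z_j^\ell-z_{j+1}z_n|^2+|z_{n-1}|^{2\ell}.
\]
Let $\gamma$ be a curve through $0$ of order $\nu$. If $\ord\gamma_n\leq2\ell\nu$, then $r\circ\gamma$ has a non-zero harmonic term of degree at most $2\ell\nu$. Otherwise some $\gamma_j$ with $j<n$ has order $\nu$, and the $j$-th square has order $2\ell\nu$. Hence $\Delta(0)\leq2\ell$, and the $z_1$-axis gives equality.

For small real $a\neq0$, the curve given by $z_1=\zeta$, $z_{j+1}=z_j^\ell/(ia)$ for $j\leq n-2$, and $z_n=ia$ shows that $\Delta(0,\dots,0,ia)\geq2\ell^{\,n-1}$. So $T(0)\geq2\ell^{\,n-1}$ by Lemma~\ref{L:T} below, and Theorem~\ref{T:type} gives equality. \hfill$\blacktriangleleft$

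\begin{example}
In Theorem~\ref{T:green}, it is not enough to consider discs centred at $w$.
\end{example}

Let $\Omega=\{|z_1^2-z_2^3|^2+|z_2|^{14}+|z_3|^2<1\}$ and $w=(0,0,1-\delta)$. If $t^{28}=\delta$, the disc $\zeta\mapsto(t^3\zeta^3,t^2\zeta^2,1-\delta)$ lies in $\Omega$. By \eqref{E:schwarz}, $\diam\{G_w<-3\}\geq e^{-6}\delta^{1/14}$.

Now let $\phi$ be any disc in $\Omega$ centred at $w$, with $\phi_1=\sum a_j\zeta^j$ and $\phi_2=\sum b_j\zeta^j$. Averaging the defining inequality over circles gives
\[
|a_1^2|^2+|2a_1a_2-b_1^3|^2+|\phi_3'(0)|^2\leq2\delta .
\]
Since $a_2$ is bounded, $\|\phi'(0)\|\leq C\delta^{1/12}$. \hfill$\blacktriangleleft$

\section{Analytical preliminaries}\label{S:ana}

In Sections~\ref{SS:green} and~\ref{SS:bergman}, $\Omega$ is a bounded pseudoconvex domain with Lipschitz boundary.

\subsection{Concerning the Green function}\label{SS:green}

\begin{result}[Harrington, \cite{Ha}]\label{R:harrington}
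There exist $\eta\in(0,1)$ and a smooth plurisubharmonic function $\rho$ on $\Omega$ such that $c\,\delta_\Omega^\eta\leq-\rho\leq C\delta_\Omega^\eta$.
\end{result}

(Smoothness can be arranged by Richberg's theorem.) In particular, $\Omega$ is hyperconvex.

Recall that $G_w$ is the largest negative plurisubharmonic function on $\Omega$ such that $G_w-\log\|\cdot-w\|$ is bounded above near $w$. By Demailly \cite{De1}, $G_w$ is continuous off $w$, it tends to $0$ at $\partial\Omega$, and $(dd^cG_w)^n$ is a point mass whose size depends only on $n$. By Stokes' theorem, $(dd^c\max\{G_w,-4\})^n$ has the same total mass. The set $\{G_w<-3\}$ is connected, since otherwise we could raise $G_w$ to $-3$ on a component not containing $w$. If $\diam\Omega\leq1$, then
\begin{equation}\label{E:pole}
\log\|z-w\|\leq G_w(z)\leq\log(\|z-w\|/\delta).
\end{equation}

\begin{result}[B{\l}ocki, {\cite[Theorem~5.2]{Bl2}}, applied to $\rho$]\label{R:blocki}
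There is an $N$ such that $\{G_w\leq-1\}\subset\{\delta_\Omega\leq\delta L^N\}$ whenever $\delta$ is sufficiently small.
\end{result}

The next lemma is a quantitative form of Walsh's translation argument \cite{Wa}; compare \cite{Bl2}.

\begin{lemma}\label{L:walsh}
Assume that $\diam\Omega\leq1$. Fix $\theta\in(0,1)$, and put $q:=1+10/\theta$, $\varrho:=\delta^q$ and $g:=\max\{G_w,-4\}$. If $\delta$ is sufficiently small, then $g\geq-\theta$ on $\{\delta_\Omega\leq2\delta^2\}$, and
\[
|g(z)-g(z')|\leq\theta\quad\text{for all }z,z'\in\Omega\text{ with }\|z-z'\|\leq\varrho .
\]
\end{lemma}

\begin{proof}
Put $\theta':=\theta/5$. For a suitable $C$ we have $CL\delta^{-\eta}\rho<\log(\delta/2)$ on $\partial\B^n(w,\delta/2)$. Consider the function that equals $\log\|z-w\|$ in that ball and $\max\{\log\|z-w\|,CL\delta^{-\eta}\rho\}$ outside it. It is negative and plurisubharmonic, hence at most $G_w$. Thus, for small $\delta$,
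\begin{equation}\label{E:collar}
G_w\geq-CL\delta^{\eta}\geq-\theta'\quad\text{on }\{\delta_\Omega\leq2\delta^2\}.
\end{equation}

Let $\|y\|\leq\varrho$, and put $v(z):=(1+\theta')G_w(z+y)-\theta'$ on $\{\delta_\Omega>\delta^2\}$. By \eqref{E:collar}, $v\leq G_w$ where $\delta_\Omega\leq2\delta^2$. On $\partial\B^n(w,\varrho)$, \eqref{E:pole} and the identity $\theta'(q-1)=2$ give
\[
v<(1+\theta')\log(2\varrho/\delta)\leq\log\varrho\leq G_w .
\]
So we may replace $G_w$ by $\max\{G_w,v\}$ on $\{\delta_\Omega>\delta^2,\ \|z-w\|>\varrho\}$ without losing plurisubharmonicity. Hence $v\leq G_w$ on that set, and there
\[
G_w(z+y)\leq\frac{g(z)+\theta'}{1+\theta'}\leq g(z)+\theta .
\]
If $\|z-w\|\leq\varrho$, then $g(z+y)=-4$ by \eqref{E:pole}. If $\delta_\Omega(z)\leq\delta^2$, then $g(z)\geq-\theta$. In every case, $g(z+y)\leq g(z)+\theta$ whenever $z$ and $z+y$ lie in $\Omega$.
\end{proof}

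\subsection{Concerning the Bergman metric}\label{SS:bergman}
The following localisation is well known; see \cite{DH,Bl2}. We include its short proof.

\begin{lemma}\label{L:bergman}
We have $b_\Omega(w;v)\geq c\|v\|/\diam\{G_w<-3\}$, where $c$ depends only on $n$.
\end{lemma}

\begin{proof}
We use the Donnelly--Fefferman estimate in the form given in \cite{Bl2}. Suppose that $\psi_1$, $\psi_2$ and $-e^{-\psi_1}$ are plurisubharmonic, and that $\alpha$ is a $\dbar$-closed $(0,1)$-form with $L^2_{\rm loc}$ coefficients such that $i\overline\alpha\wedge\alpha\leq H\,i\partial\dbar\psi_1$. Then $\dbar U=\alpha$ has a solution with $\int|U|^2e^{-\psi_2}\leq C\int He^{-\psi_2}$, where $C$ is an absolute constant.

Let $\|v\|=1$ and $D:=\diam\{G_w<-3\}$. Let $f_0$ be holomorphic on $\Omega$, with $L^2$-norm $1$ and $|f_0(w)|^2=K(w)$, and put $f_1:=\langle z-w,v\rangle f_0$. Fix a smooth function $\chi$ that equals $1$ on $(-\infty,-4]$ and $0$ on $[-3,\infty)$. Apply the estimate with
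\begin{gather*}
\alpha=f_1\,\dbar(\chi\circ G_w),\qquad H=|f_1G_w\,\chi'(G_w)|^2,\\
\psi_1=-\log(-G_w),\qquad\psi_2=2(n+1)G_w .
\end{gather*}
We get $\int|U|^2e^{-\psi_2}\leq CD^2$. Near $w$, the function $U$ is holomorphic and must vanish to second order. So $f:=(\chi\circ G_w)f_1-U$ is holomorphic, has $L^2$-norm at most $CD$, and satisfies $f(w)=0$ and $|f'(w)v|^2=K(w)$. The extremal characterisation of $b_\Omega$ gives the claim.
\end{proof}

The potential $\log K$ of the Bergman metric grows only logarithmically. It can therefore be turned into a bounded function at almost no cost.

\begin{proposition}\label{P:weights}
Suppose that $b_\Omega(z;v)\geq c\,\delta_\Omega(z)^{-\sigma}\|v\|$ on $\Omega\times\C^n$, and let $0<s<\sigma\leq1/2$.
\begin{itemize}
\item[$(i)$] There is a bounded smooth function $\lambda$ on $\Omega$ with $\Levi\lambda(v)\geq c\,\delta_\Omega^{-2s}\|v\|^2$.
\item[$(ii)$] If $2s<\eta$, or if $\partial\Omega$ is of class $\smoo^2$, there is a continuous function $\psi$ on $\Omega$ such that $\psi-\|\cdot\|^2$ is plurisubharmonic and $-C\delta_\Omega^{2s}\leq\psi<0$.
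\end{itemize}
\end{proposition}

\begin{proof}
We have $c\leq K\leq C\delta_\Omega^{-2n}$. Put $\Phi:=\log K+C$, with $C$ chosen so that $\Phi\geq1$. Let $\tau$ be a $\smoo^2$ function on $\Omega$, or on the part of $\Omega$ near $\partial\Omega$. Assume that $e^{-\tau}$ is comparable to a positive power of $\delta_\Omega$, and that
\begin{equation}\label{E:tau}
Q(v):=\Levi\tau(v)+C_0\|v\|^2\geq\gamma|\partial\tau(v)|^2
\end{equation}
for some $\gamma\in(0,1]$ and $C_0\geq0$. Let $0<a'<a<\gamma$. Then
\begin{align*}
e^{a\tau}\Levi(e^{-a\tau}\Phi^2)
&=2\Phi\, b_\Omega^2+2|\partial\Phi-a\Phi\,\partial\tau|^2-\Phi^2\big(a\Levi\tau+a^2|\partial\tau|^2\big)
\geq2b_\Omega^2-2\Phi^2Q,\\
e^{a'\tau}\Levi(-e^{-a'\tau})
&=a'\big(\Levi\tau-a'|\partial\tau|^2\big)\geq a'(1-a'/\gamma)Q-C_0\|v\|^2 .
\end{align*}
The function $\Phi^2e^{-(a-a')\tau}$ is bounded. So, for large $A$, the function $\lambda:=e^{-a\tau}\Phi^2-Ae^{-a'\tau}$ satisfies
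\begin{equation}\label{E:lambda}
-Ae^{-a'\tau}\leq\lambda<0,\qquad
\Levi\lambda(v)\geq\big(c\,e^{-a\tau}\delta_\Omega^{-2\sigma}-AC_0e^{-a'\tau}\big)\|v\|^2 .
\end{equation}

The function $\tau=-\log(-\rho)$ satisfies \eqref{E:tau} on $\Omega$ with $\gamma=1$ and $C_0=0$. Taking $a$ small gives $(i)$. If $2s<\eta$, take $a'=2s/\eta<a<\min\{1,2\sigma/\eta\}$. Then a large multiple of $\lambda$ has the properties required in $(ii)$.

Now suppose that $\partial\Omega$ is of class $\smoo^2$, and take $\tau=-\log\delta_\Omega$. Near $\partial\Omega$, the function $\delta_\Omega$ is $\smoo^2$ up to the boundary. By Oka's lemma, $\Levi\delta_\Omega\leq0$ on the kernel of $\partial\delta_\Omega$. Hence $\Levi\delta_\Omega(v)\leq C\|v\|\,|\partial\delta_\Omega(v)|$ for all $v$, that is,
\[
\Levi\tau(v)\geq|\partial\tau(v)|^2-C\|v\|\,|\partial\tau(v)| .
\]
So \eqref{E:tau} holds for every $\gamma<1$, with a suitable $C_0$. Take $a'=2s<a<2\sigma$ and $\gamma\in(a,1)$. By \eqref{E:lambda}, $\Levi\lambda(v)\geq\|v\|^2$ on $\{\delta_\Omega\leq t_0\}$ for some $t_0>0$.

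Choose $C_1>\sup_\Omega\|z\|^2$, and then $B\geq1$ such that $B\lambda<-C_1$ on $\{\delta_\Omega=t_0\}$. Let $\psi$ equal $\max\{B\lambda,\|z\|^2-C_1\}$ on $\{\delta_\Omega\leq t_0\}$ and $\|z\|^2-C_1$ elsewhere. This function satisfies $(ii)$.
\end{proof}

\subsection{Concerning the $\dbar$-Neumann problem}
In the next two results, $\Omega$ is a bounded pseudoconvex domain with $\smoo^\infty$ boundary and $p\in\partial\Omega$.

\begin{result}[Catlin, {\cite[Theorem~2.2]{C2}}, in the form given by Straube \cite{St}]\label{R:suff}
Let $0<s<1/2$, and let $U$ be a neighbourhood of $p$. Suppose that there is a bounded smooth function $\lambda$ on $U\cap\Omega$ with $\Levi\lambda(v)\geq c\,\delta_\Omega^{-2s}\|v\|^2$. Then a subelliptic estimate of order $s$ holds at $p$.
\end{result}

\begin{result}[Catlin, \cite{C1}; see also \cite{CD}]\label{R:nec}
Suppose that a subelliptic estimate of order $s$ holds at $p$, and that there are discs as in Definition~\ref{D:T} with exponent $T$. Then $s\leq1/T$.
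\end{result}

\section{Geometric preliminaries}\label{S:geom}

\subsection{Orders of contact}
In this subsection, $\Omega$ is pseudoconvex with $\smoo^\infty$ boundary.

\begin{lemma}\label{L:T}
The function $T(\cdot)$ is upper semicontinuous on $\partial\Omega$, and $T(p)\geq\Delta(p)\geq2$.
\end{lemma}

\begin{proof}
The first claim follows by choosing a diagonal sequence of discs. A complex tangent line gives $\Delta(p)\geq2$. Let $\gamma$ be a curve through $p$ of order $\nu$, with $r\circ\gamma=O(|\zeta|^\mu)$. Fix a small $c>0$, and consider the discs $\phi(\zeta)=\gamma(x+cx\zeta)$ as $x\to0^+$. Then $t:=\|\phi'(0)\|$ is comparable to $x^\nu$, and we have $\|\phi'\|\leq2t$ and $r\circ\phi=O(t^{\mu/\nu})$. Hence $T(p)\geq\mu/\nu$.
\end{proof}

\begin{result}[D'Angelo, \cite{DA1}; see also {\cite[Chapters~2 and~4]{DA2}}]\label{R:dangelo}
\ 
\begin{itemize}
\item[$(a)$] Let $\gamma$ be a holomorphic curve through $p$ such that $r\circ\gamma$ vanishes to finite order $\mu$ and has no terms $\zeta^j$ with $j\leq\mu$. Then $\mu$ is even, and the coefficient of $|\zeta|^\mu$ in $r\circ\gamma$ is positive.
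\item[$(b)$] Let $I$ be a proper ideal in the ring $\hol_k$ of holomorphic germs at $0\in\C^k$. Suppose that for each non-constant curve $\gamma$ through $0$ there is an $F\in I$ with $\ord(F\circ\gamma)\leq\tau\ord\gamma$. Then $\dim_\C\hol_k/I\leq\tau^k$.
\end{itemize}
\end{result}

\subsection{Two propositions on branched coverings}
A proper holomorphic map $h$ from a non-empty open set $\Pi\subset\C^n$ to $\B^n$ is a branched covering of some finite degree $d$. Given a holomorphic function on $\Pi$, the elementary symmetric functions of its values on $h^{-1}(\xi)$, counted with multiplicity, are holomorphic in $\xi$.

\begin{proposition}\label{P:diam}
Let $\Pi\subset\C^n$ be open, with $\diam\Pi\leq1$. Let $h:\Pi\to\B^n$ be a proper holomorphic map of degree $d$ with $\|h'\|\leq e^{2M}$, where $M\geq1$. Suppose that $\|\phi'(0)\|\leq R$ for every holomorphic $\phi:\D\to\Pi$. Then every connected set $S\subset\{\|h\|\leq1/20\}$ satisfies
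\[
\diam S\leq Cd^3MR,
\]
where $C$ depends only on $n$.
\end{proposition}

\begin{proof}
Let $J:=\det h'$, and let $\mathcal N(\xi)$ be the product of the values of $J$ on $h^{-1}(\xi)$. Then $\mathcal N$ is holomorphic, $|\mathcal N|\leq e^{2nMd}$, and $h$ is an unbranched covering over $\{\mathcal N\neq0\}$. The image of $\{|J|<c\}$ has volume at most $c^2\vol\Pi$. So, for a suitable $c=c(n)$, there is a point $\xi_0$ with $\|\xi_0\|<1/20$ and $|\mathcal N(\xi_0)|\geq c^d$.

Fix a complex linear functional $l$ of norm $1$ and a point $a\in S$. Write $h(a)=\xi_0+\zeta_ae$, where $\|e\|=1$ and $|\zeta_a|<1/10$. By Jensen's formula on $\{|\zeta|\leq9/10\}$, the function $\zeta\mapsto\mathcal N(\xi_0+\zeta e)$ has $Z\leq CMd$ zeros in $\{|\zeta|\leq1/2\}$. Put $\beta:=1/(32(Z+1))$. We can choose $x\in(1/8,1/4)$ so that the circle $\{|\zeta|=x\}$ is at distance at least $\beta$ from all these zeros.

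On each disc of radius $\beta$ centred on this circle, the map $\zeta\mapsto\xi_0+\zeta e$ has $d$ holomorphic lifts to $\Pi$. Their derivatives at the centre have norm at most $R/\beta$. Hence
\[
\Gamma_0:=h^{-1}\{\xi_0+\zeta e:|\zeta|=x\}
\]
is a union of $d$ arcs of total length at most $\Lambda:=2\pi dR/\beta\leq Cd^2MR$.

Let $\Gamma:=h^{-1}\{\xi_0+\zeta e:|\zeta|\leq x\}$, and put
\[
P(\zeta,\omega):=\prod_{z\in h^{-1}(\xi_0+\zeta e)}\big(\omega-l(z)\big).
\]
Suppose that a vertical line in $\C$ misses $l(\Gamma_0)$. By the argument principle, the number of zeros of $P(\cdot,\omega)$ in $\{|\zeta|<x\}$ is constant as $\omega$ moves along this line. This number is $0$ when $|\omega|$ is large, so the line misses $l(\Gamma)$. Thus $\re l(\Gamma)=\re l(\Gamma_0)$, and this set has one-dimensional measure at most $\Lambda$.

As $\zeta$ moves along the segment from $\zeta_a$ to $0$, we can follow a root of $P(\zeta,\cdot)$ continuously, starting at $l(a)$. Its real part stays in $\re l(\Gamma)$. Hence $|\re l(a)-\re l(b)|\leq\Lambda$ for some $b\in h^{-1}(\xi_0)$.

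The point $\xi_0$ does not depend on $a$. So the interval $\re l(S)$ is covered by $d$ intervals of length at most $Cd^2MR$. Since $l$ was arbitrary, the result follows.
\end{proof}

The next proposition is the main step of the paper.

\begin{proposition}\label{P:cover}
Let $\Omega$ be a pseudoconvex domain with Lipschitz boundary and $\diam\Omega\leq1$. There is a constant $A=A(n)$ with the following property. If $\delta=\delta_\Omega(w)$ is sufficiently small and $M:=AL$, then there exist an open set $\Pi$ and a proper holomorphic map $h:\Pi\to\B^n$ such that
\begin{itemize}
\item[$(i)$] $\{G_w\leq-3\}\subset\Pi\subset\{G_w<-1\}$, and $\|h\|\leq1/20$ on $\{G_w\leq-3\}$;
\item[$(ii)$] $\|h'\|\leq e^{2M}$ on $\Pi$;
\item[$(iii)$] the degree of $h$ is at most $CM^n$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\theta:=1/(50n)$, and let $q$, $\varrho$ and $g$ be as in Lemma~\ref{L:walsh}. Set
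\[
M:=(n+1)qL/\theta,\qquad E:=e^{\theta M}=\varrho^{-n-1},\qquad\sigma:=e^{-M/2}=E^{-25n}.
\]
As $\delta\to0$ we have $\varrho\to0$ and $E\to\infty$, which lets us absorb constants. Let $X:=\{z\in\Omega:\delta_\Omega(z)\geq\delta^2\}$. By Lemma~\ref{L:walsh}, $\B^n(z,\varrho)\subset X$ whenever $g(z)\leq-1$.

\medskip
\noindent\textbf{Step 1.} \emph{Approximating $g$ by holomorphic functions.}

Let $(s_j)$ be an orthonormal basis of the space of holomorphic functions in $L^2(\Omega,e^{-2M(g+2)}dV)$. Then
\[
c\,e^{2M(g+2)}\leq\sum_j|s_j|^2\leq C\varrho^{-2n}E^2e^{2M(g+2)}\quad\text{on }X .
\]
The first inequality is the Ohsawa--Takegoshi theorem \cite{OT} for extension from a point. The second follows from the sub-mean value inequality on balls of radius $\varrho$, together with Lemma~\ref{L:walsh}. The series converges uniformly on the compact set $X$. So, for some finite $k$, the map $F:=(s_1,\dots,s_k)$ satisfies
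\begin{equation}\label{E:F}
E^{-2}\leq\|F\|\,e^{-M(g+2)}\leq E^2\quad\text{on }X .
\end{equation}
We shall not need any bound on $k$.

\medskip
\noindent\textbf{Step 2.} \emph{A random projection to $\C^n$.}

Let $\mathsf A$ be an $n\times k$ matrix of independent standard complex Gaussian variables, and put $H:=\mathsf AF$. For each $z\in X$, the vector $H(z)/\|F(z)\|$ is a standard Gaussian vector in $\C^n$. Its squared norm has mean $n$, and its norm is at most $t$ with probability at most $t^{2n}$. By Fubini's theorem and Markov's inequality, we can fix $\mathsf A$ so that
\begin{equation}\label{E:random}
\int_X\frac{\|H\|^2}{\|F\|^2}\,dV\leq C
\quad\text{and}\quad
\vol\big\{z\in X:\|H\|\leq2\sigma E^4\|F\|\big\}\leq C(\sigma E^4)^{2n}.
\end{equation}
If $g(z)\leq-1$, then $\|F\|\leq E^3e^{M(g(z)+2)}$ on $\B^n(z,\varrho)$. The first inequality in \eqref{E:random} and the Cauchy estimates on this ball give
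\begin{equation}\label{E:H}
\|H(z)\|+\|H'(z)\|\leq C\varrho^{-n-1}E^3e^{M(g(z)+2)}\leq E^5e^{M(g(z)+2)} .
\end{equation}

\medskip
\noindent\textbf{Step 3.} \emph{Properness.}

For $j=1,2$, let $Y_j:=\{|g+2|\leq j\theta\}$. Put
\[
Z:=\{z\in Y_1:\|H(z)\|\leq\sigma\},\qquad\varrho_1:=\sigma E^{-7}<\varrho .
\]
If $z\in Z$, then $\B^n(z,\varrho)\subset Y_2$. On $Y_2$ we have $\|H'\|\leq E^7$ by \eqref{E:H}, and $\|F\|\geq E^{-4}$ by \eqref{E:F}. Therefore
\[
\|H\|\leq2\sigma\leq2\sigma E^4\|F\|\quad\text{on }\B^n(z,\varrho_1).
\]
Choose a maximal family of disjoint balls $\B^n(z_i,\varrho_1)$ with centres in $Z$. By \eqref{E:random}, it has at most $C(\sigma E^4/\varrho_1)^{2n}=CE^{22n}$ members. The open set $O:=\bigcup_i\B^n(z_i,3\varrho_1)$ contains $Z$. Each of its finitely many components has diameter at most
\[
CE^{22n}\varrho_1\leq CE^{-3n}<\varrho .
\]

Let $V$ be the union of $\{g<-2\}$ and those components of $O$ that meet $\{g=-2\}$. By Lemma~\ref{L:walsh}, the closures of these components lie in $Y_1$. Thus $V$ is open, $V\subset\{g\leq-2+\theta\}\Subset\Omega$, and $\partial V\subset Y_1$.

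We claim that $\partial V\cap O=\emptyset$. A point of $\partial V$ lies either on the boundary of a component of $O$ or in $\{g=-2\}$. In the first case it is not in $O$. In the second case, if it were in $O$, it would lie in $V$. This proves the claim. Since $Z\subset O$, we conclude that $\|H\|>\sigma$ on $\partial V$.

Put $h:=H/\sigma$ and $\Pi:=\{z\in V:\|h(z)\|<1\}$. Then $h:\Pi\to\B^n$ is proper. By \eqref{E:H}, we have $\|h\|\leq E^5e^{-M/2}\leq1/20$ on $\{g\leq-3\}$, and
\begin{equation}\label{E:h}
\|h\|+\|h'\|\leq E^5e^{3M/2}\leq e^{2M}\quad\text{on }\{g\leq-1\}.
\end{equation}
This proves $(i)$ and $(ii)$.

\medskip
\noindent\textbf{Step 4.} \emph{The degree.}

Let $W:=\{g<-1\}$, and consider the continuous plurisubharmonic functions
\[
v_1:=9M(g+1),\qquad v_2:=\tfrac12\log(1+\|h\|^2)-3M .
\]
By \eqref{E:h}, $v_2\leq0=v_1$ on $\partial W$. On $\Pi$ we have $g<-4/3$, and so $v_1<-3M\leq v_2$. The comparison principle gives
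\[
\int_\Pi(dd^cv_2)^n\leq\int_{W\cap\{v_1<v_2\}}(dd^cv_1)^n\leq(9M)^n\int_\Omega(dd^cg)^n=CM^n .
\]
The left-hand side equals the degree of $h$ times $\int_{\B^n}\big(\tfrac12dd^c\log(1+\|\xi\|^2)\big)^n$. This proves $(iii)$.
\end{proof}

\section{The proof of Theorem~\ref{T:green}}

A dilation changes $L$ by an additive constant, and $R_\Omega$ is non-decreasing. So we may assume that $\diam\Omega\leq1$.

Let $\Pi$ and $h$ be given by Proposition~\ref{P:cover}. By Result~\ref{R:blocki}, $\delta_\Omega\leq\delta L^N$ on $\Pi$. Hence Proposition~\ref{P:diam} applies to the connected set $S=\{G_w<-3\}$, with $R=R_\Omega(\delta L^N)$, $M=AL$ and $d\leq CL^n$. It yields
\[
\diam\{G_w<-3\}\leq CL^{3n+1}R_\Omega(\delta L^N).
\]
The estimate for $b_\Omega$ now follows from Lemma~\ref{L:bergman}. \qed

\section{The proof of Theorem~\ref{T:MA}}\label{S:MA}

Let $\eps_0:=1/2$ if $\partial\Omega$ is of class $\smoo^2$. Otherwise let $\eps_0:=\eta/2$, with $\eta$ as in Result~\ref{R:harrington}.

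\medskip
\noindent$(a)\Rightarrow(b)$. Suppose that $k_\Omega(z;v)\geq c\,\delta_\Omega(z)^{-\sigma}\|v\|$ for some $\sigma>0$. Then $R_\Omega(t)\leq Ct^\sigma$. By Theorem~\ref{T:green}, for each $s<\sigma$ we have $b_\Omega(z;v)\geq c\,\delta_\Omega(z)^{-s}\|v\|$ near $\partial\Omega$, and hence on $\Omega$. This step does not use the condition $\eps\leq\eps_0$.

\medskip
\noindent$(b)\Rightarrow(c)$. Let $\psi$ be given by Proposition~\ref{P:weights}$(ii)$, and extend it by $0$ to $\partial\Omega$. For each $p\in\partial\Omega$, the function $\psi-\|\cdot-p\|^2$ is a continuous plurisubharmonic peak function at $p$. So $\Omega$ is $B$-regular, and \eqref{E:MA} has a unique solution $u$; see \cite[Theorems~1.7 and~4.1]{Bl1}. The rest is the barrier argument of \cite{BT}.

For large $A$, the functions $A\psi\pm\varphi$ are plurisubharmonic, and $(dd^c(A\psi+\varphi))^n\geq f\,dV$. The comparison principle and the maximum principle give $\varphi+A\psi\leq u\leq\varphi-A\psi$. Therefore
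\begin{equation}\label{E:bdy}
|u(z)-u(\xi)|\leq C\|z-\xi\|^{2s}\quad\text{for }z\in\overline\Omega,\ \xi\in\partial\Omega .
\end{equation}
For $y\in\C^n$, consider on $\Omega_y:=\Omega\cap(\Omega-y)$ the function
\[
u_y(z):=u(z+y)+B_1\|y\|^{2s}\big(\|z\|^2-B_2\big).
\]
The $n$-th root of the Monge--Amp\`ere density is superadditive (see \cite{BT,Bl1}), and $f^{1/n}\in\smoo^{0,2s}(\overline\Omega)$. So $(dd^cu_y)^n\geq f\,dV$ if $B_1$ is large. By \eqref{E:bdy}, $u_y\leq u$ on $\partial\Omega_y$ if $B_2$ is large. Both constants can be chosen independently of $y$. By the comparison principle, $u_y\leq u$ on $\Omega_y$. Hence $u\in\smoo^{0,2s}(\overline\Omega)$.

\medskip
\noindent$(c)\Rightarrow(d)$. This is a special case.

\medskip
\noindent$(d)\Rightarrow(a)$. This is contained in \cite[Proposition~3.4]{BM}; here is a direct argument. Let $u$ be the canonical function. By the maximum principle, $u\leq-2\|\cdot\|^2$. Let $\phi:\D\to\Omega$ be holomorphic, with $\phi(0)=z$. The sub-mean value inequality for $u\circ\phi$ gives $u(z)\leq-2\|z\|^2-2\|\phi'(0)\|^2$. Thus
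\[
2\|\phi'(0)\|^2\leq\big|u(z)+2\|z\|^2\big|\leq C\delta_\Omega(z)^{2s},
\]
which is $(a)$. \qed

\section{The proofs of Theorems~\ref{T:sub} and~\ref{T:type} and of Corollary~\ref{C:MA}}

\begin{proof}[The proof of Theorem~\ref{T:sub}]
By Result~\ref{R:nec}, $\eps(p)\leq1/T(p)$. It remains to prove that $1/T(p)\leq\kappa(p)\leq\eps(p)$.

\medskip
\noindent\textbf{Step 1.} \emph{The inequality $1/T(p)\leq\kappa(p)$.}

Let $s>\kappa(p)$ and $0<T<1/s$. There is a sequence of holomorphic discs $\phi:\D\to\Omega$ whose centres $w$ tend to $p$ and which satisfy $\|\phi'(0)\|\geq\delta^s$. We omit the index. By \eqref{E:schwarz} and Result~\ref{R:blocki}, $|r\circ\phi|\leq C\delta L^N$ on $\{|\zeta|\leq1/e\}$.

We now apply Brody's reparametrisation. Let $\zeta_0$ maximise $(L^{-1}-|\zeta|)\|\phi'(\zeta)\|$ over $|\zeta|\leq L^{-1}$, and call the maximum $2t$. Then $\delta^s/(2L)\leq t\leq C/L$. The disc
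\[
\widetilde\phi(\zeta):=\phi\big(\zeta_0+\tfrac12(L^{-1}-|\zeta_0|)\zeta\big)
\]
satisfies $\|\widetilde\phi'(0)\|=t$, $\|\widetilde\phi'\|\leq2t$ and $\|\widetilde\phi(0)-w\|\leq C/L$. Since $sT<1$, we also have $|r\circ\widetilde\phi|\leq C\delta L^N\leq t^T$ for small $\delta$. Hence $T(p)\geq T$. Letting $T\to1/s$ and then $s\to\kappa(p)$ completes this step.

\medskip
\noindent\textbf{Step 2.} \emph{The inequality $\kappa(p)\leq\eps(p)$.}

A ball internally tangent at $p$ shows that $\kappa(p)\leq1/2$. We may assume that $\kappa(p)>0$. Let $0<s<\sigma<\sigma'<\kappa(p)$. Let $B$ be a small ball centred at $p$, and put $\Omega':=\Omega\cap B$. Since $\partial B$ meets $\partial\Omega$ transversally, $\Omega'$ is a pseudoconvex domain with Lipschitz boundary.

On $\Omega'$ we have $\delta_{\Omega'}=\min\{\delta_\Omega,\delta_B\}$ and $k_{\Omega'}\geq\max\{k_\Omega,k_B\}$. Also $k_B(z;v)\geq c\,\delta_B(z)^{-1/2}\|v\|$. Hence
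\[
k_{\Omega'}(z;v)\geq c\,\delta_{\Omega'}(z)^{-\sigma'}\|v\| .
\]
By the first implication in Section~\ref{S:MA}, $b_{\Omega'}$ satisfies the same bound with exponent $\sigma$. Proposition~\ref{P:weights}$(i)$ then gives a bounded smooth function $\lambda$ on $\Omega'$ with
\[
\Levi\lambda(v)\geq c\,\delta_{\Omega'}^{-2s}\|v\|^2\geq c\,\delta_\Omega^{-2s}\|v\|^2 .
\]
By Result~\ref{R:suff}, $\eps(p)\geq s$.
\end{proof}

The next proof adapts D'Angelo's holomorphic decomposition \cite{DA1} from single curves to sequences of discs.

\begin{proof}[The proof of Theorem~\ref{T:type}]
The lower bound is Lemma~\ref{L:T}, and the last assertion follows from the upper bound and Theorem~\ref{T:sub}. To prove the upper bound, let $(\phi_j)$ satisfy \eqref{E:family} with exponent $T$. Fix an integer $k\geq\max\{T,m\}$.

Let $X(y):=(y^\alpha)_{1\leq|\alpha|\leq k}\in\C^{N_1}$. For $a$ near $p$, the Taylor polynomial of order $k$ of $y\mapsto r(a+y)$ has the form
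\[
r(a)+\re h_a(y)+\langle C_aX(y),X(y)\rangle .
\]
Here $h_a$ is a holomorphic polynomial with $h_a(0)=0$, the matrix $C_a$ is Hermitian, and both depend continuously on $a$. Put $f_a:=\frac12(C_aX+X)$ and $g_a:=\frac12(C_aX-X)$. Then, uniformly in $a$,
\begin{equation}\label{E:decomp}
r(a+y)=r(a)+\re h_a(y)+\|f_a(y)\|^2-\|g_a(y)\|^2+O(\|y\|^{k+1}).
\end{equation}

\medskip
\noindent\textbf{Step 1.} \emph{For every unitary $U$, the ideal generated by the components of $\Psi:=(h_p,f_p-Ug_p)$ has codimension $D\leq(m/2)^{n-1}$ in $\hol_n$.}

This is due to D'Angelo, and we recall the argument. The hypersurface $\{h_p=0\}$ is smooth at $0$. Let $\gamma$ be a curve in it through $0$, of order $\nu$. Then $r(p+\gamma)$ has order $\mu\leq m\nu<(k+1)\nu$. By \eqref{E:decomp}, it has no terms $\zeta^j$ with $j\leq\mu$.

By Result~\ref{R:dangelo}$(a)$, $\mu$ is even, and the coefficients of $\zeta^{\mu/2}$ in $f_p\circ\gamma$ and $g_p\circ\gamma$ have different norms. So $(f_p-Ug_p)\circ\gamma$ has order at most $m\nu/2$. Now apply Result~\ref{R:dangelo}$(b)$ on the hypersurface $\{h_p=0\}$.

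\medskip
\noindent\textbf{Step 2.} \emph{Polarisation.}

Fix $\beta>0$ and an integer $J\geq T/\beta$. We drop the index $j$, and put $a:=\phi(0)$. Let $y(\zeta)$ be the Taylor polynomial of degree $J$ of $\phi(t^\beta\zeta)-a$. The Taylor coefficients of $\phi-a$ have norm at most $2t$. Hence, on $\overline\D$,
\begin{equation}\label{E:y}
y(\zeta)=y'(0)\zeta+O(t^{1+2\beta}),\qquad\|y'(0)\|=t^{1+\beta},\qquad r(a+y(\zeta))=O(t^T).
\end{equation}
By \eqref{E:decomp}, the function
\[
r(a)+\re(h_a\circ y)+\|f_a\circ y\|^2-\|g_a\circ y\|^2
\]
is $O(t^T)$ on $\overline\D$. It is a polynomial in $\zeta,\overline\zeta$ of bounded degree, so all its coefficients are $O(t^T)$.

Let $\mathsf F$ and $\mathsf G$ be the $N_1\times kJ$ matrices whose columns are the coefficients of $f_a\circ y$ and $g_a\circ y$. The harmonic terms give $h_a\circ y=O(t^T)$. The remaining terms give $\mathsf F^*\mathsf F-\mathsf G^*\mathsf G=O(t^T)$.

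Write $|\mathsf F|:=(\mathsf F^*\mathsf F)^{1/2}$. The square root is $\frac12$-H\"older on positive semidefinite matrices, so $|\mathsf F|-|\mathsf G|=O(t^{T/2})$. The maximum of $\re\tr(U\mathsf G\mathsf F^*)$ over unitary $U$ is the trace norm of $\mathsf G\mathsf F^*$. By polar decomposition this equals the trace norm of $|\mathsf G||\mathsf F|$, which is at least $\tr(|\mathsf G||\mathsf F|)$. So some unitary $U$ satisfies, in the Hilbert--Schmidt norm,
\[
\|\mathsf F-U\mathsf G\|\leq\big\||\mathsf F|-|\mathsf G|\big\|=O(t^{T/2}).
\]
Restoring the index, we have polynomial maps $\Psi_j:=(h_{a_j},f_{a_j}-U_jg_{a_j})$ such that
\begin{equation}\label{E:Psi}
\Psi_j\circ y_j=O(t_j^{T/2})\quad\text{on }\overline\D .
\end{equation}
After passing to a subsequence, $U_j$ converges. Then $\Psi_j$ converges to a map $\Psi$ as in Step~1.

\medskip
\noindent\textbf{Step 3.} \emph{Elimination.}

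Let $\mathcal P$ be the space of polynomial maps $\C^n\to\C^{1+N_1}$ of degree at most $k$. Take the ring of holomorphic germs on $\C^n\times\mathcal P$ at $(0,\Psi)$, and let $\mathcal M$ be its quotient by the components of $(z,\Theta)\mapsto\Theta(z)$. By Step~1 and the Weierstrass finiteness theorem, $\mathcal M$ is generated by $D$ elements as a module over the germs on $\mathcal P$ at $\Psi$.

Fix a coordinate $z_i$, and apply the Cayley--Hamilton theorem to multiplication by $z_i$ on $\mathcal M$. We obtain monic polynomials $P_\Theta$ of degree $D$ such that
\begin{equation}\label{E:CH}
|P_\Theta(z_i)|\leq C\|\Theta(z)\|\quad\text{for }(z,\Theta)\text{ near }(0,\Psi).
\end{equation}
By \eqref{E:y} and Rouch\'e's theorem, for large $j$ the image of some coordinate of $y_j$ contains a disc of radius $ct_j^{1+\beta}$. On a disc of radius $x$, a monic polynomial of degree $D$ has supremum norm at least $x^D$. So \eqref{E:Psi} and \eqref{E:CH} give
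\[
t_j^{(1+\beta)D}\leq Ct_j^{T/2}.
\]
Hence $T\leq2(1+\beta)D\leq2(1+\beta)(m/2)^{n-1}$. Letting $\beta\to0$ completes the proof.
\end{proof}

\begin{proof}[The proof of Corollary~\ref{C:MA}]
Suppose that $m<\infty$. By Theorem~\ref{T:type}, $2\leq m\leq T\leq2(m/2)^{n-1}$. By Theorem~\ref{T:sub} and the compactness of $\partial\Omega$, condition $(a)$ of Theorem~\ref{T:MA} holds with $\eps=1/T$. So the canonical function exists and is H\"older continuous with every exponent less than $2/T$.

Conversely, suppose that the canonical function lies in $\smoo^{0,\alpha}(\overline\Omega)$ for some $\alpha\in(0,1]$. By Theorem~\ref{T:MA}, $\kappa(p)\geq\alpha/2$ for all $p$. By Theorem~\ref{T:sub} and Lemma~\ref{L:T}, $m\leq T\leq2/\alpha$.
\end{proof}

\end{document}
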